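\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{High-girth Ramanujan graphs of every degree\\ with vertex expansion $d/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
McKenzie and Mohanty constructed near-Ramanujan graphs of logarithmic girth containing a small set of vertex expansion $\frac{d+1}{2}$, for $d-1$ prime. Kamber and Kaufman found Ramanujan graphs of logarithmic girth with a small set of expansion $\frac d2$, for $d-1$ a prime power. We remove the restriction on the degree and determine how small the set can be. For every $d\ge3$ we prove the following.
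\begin{enumerate}
\item For all large $n$ with $dn$ even, some nonbipartite $d$-regular Ramanujan graph on $n$ vertices has girth at least $(\frac13-o(1))\log_{d-1}n$ and a set of at most $n^{1/6}$ vertices with expansion exactly $\frac d2$. In bipartite Ramanujan graphs we reach girth $(\frac23-o(1))\log_{d-1}n$ with a set of at most $n^{1/3}$ vertices.
\item A finite graph is a subgraph of infinitely many $d$-regular Ramanujan graphs if and only if an explicit matrix attached to it is positive semidefinite. Consequently, among large Ramanujan graphs of girth at least $2g$, the least size of a set with expansion at most $\frac d2$ is exactly the least order of a $d$-regular graph of girth at least $g$.
\end{enumerate}
The proofs use eigenvalue rigidity for random regular graphs, biased edge switchings, a variance bound for the resolvent near the spectral edge, and interlacing families with prescribed signs.
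\end{abstract}

\section{Introduction}
This paper studies how much vertex expansion can be guaranteed by eigenvalues and girth together. The \emph{vertex expansion} of a nonempty set $U$ in a $d$-regular graph $G$ is $|\Gamma(U)|/|U|$, where $\Gamma(U)$ is the set of vertices with a neighbor in $U$. We call $G$ \emph{Ramanujan} if $\lambda(G):=\max\{\lambda_2,-\lambda_n\}\le2\sqrt{d-1}$. We call it \emph{bipartite Ramanujan} if it is bipartite and $\lambda_2\le2\sqrt{d-1}$.

Kahale \cite{Kah} showed that in such graphs every set of $o(n)$ vertices has expansion at least $d/2-o(1)$. This is about half of what a random graph achieves. The value $d/2$ matters because any larger expansion forces some vertex to have a unique neighbor in $U$. Call a nonempty set $U$ \emph{paired} if every vertex of $\Gamma(U)$ has exactly two neighbors in $U$. A paired set has expansion exactly $d/2$ and no unique neighbor.

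Kahale's near-Ramanujan examples with expansion $d/2$ contain $4$-cycles. McKenzie and Mohanty \cite{MM} showed that short cycles are not the cause. For $d-1$ prime, they built graphs with $\lambda(G)\le2\sqrt{d-1}+O(1/\log n)$, girth $(\frac23-o(1))\log_{d-1}n$, and a set of at most $n^{1/3}$ vertices with expansion $(d+1)/2$. Kamber and Kaufman \cite{KK} then found paired sets of size $O(\sqrt n)$ in arithmetic Ramanujan graphs, for $d-1$ a prime power. Both results depend on arithmetic constructions, which leaves the following question.
\begin{quote}
\emph{In an arbitrary degree, can the exact Ramanujan bound and logarithmic girth force expansion above $d/2$? If not, how small can the offending set be?}
\end{quote}
We answer the first part in the negative.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $\eps>0$. For every large $n$ with $dn$ even, there is a $d$-regular graph $G$ on $n$ vertices with $\lambda(G)\le2\sqrt{d-1}$, girth at least $(\frac13-\eps)\log_{d-1}n$, and a paired set of at most $n^{1/6}$ vertices.
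\end{theorem}

With bipartite graphs we also match the girth and the set size of \cite{MM}.

\begin{theorem}\label{thm:bip}
Let $d\ge3$ and $\eps>0$. For infinitely many $n$ there is a $d$-regular bipartite Ramanujan graph on $n$ vertices with girth at least $(\frac23-\eps)\log_{d-1}n$ and a paired set of at most $n^{1/3}$ vertices.
\end{theorem}

The method identifies all finite subgraphs of large Ramanujan graphs. For a graph $F$ of maximum degree at most $d$, with adjacency matrix $A_F$ and degree matrix $D_F$, put
\[
M_F^{\sigma}=2\sqrt{d-1}\,I-\sigma A_F-\frac{dI-D_F}{\sqrt{d-1}}\quad(\sigma=\pm1),\qquad M_F=M_F^{+}.
\]

\begin{theorem}\label{thm:sub}
Let $d\ge3$, and let $F$ be a finite graph of maximum degree at most $d$.
\begin{enumerate}
\item If $M_F\succeq0$, then for every $n\ge\max\{n_0(d),|V(F)|^{1001}\}$ with $dn$ even, $F$ is an induced subgraph of a $d$-regular Ramanujan graph on $n$ vertices in which every cycle not contained in $F$ has length at least $\frac15\log_{d-1}n$.
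\item Otherwise $F$ is a subgraph of only finitely many $d$-regular graphs with $\lambda_2\le2\sqrt{d-1}$.
\end{enumerate}
\end{theorem}

This settles the second part of the question. For $g\ge3$, let $m(d,g)$ be the least order of a $d$-regular graph of girth at least $g$.

\begin{corollary}\label{cor:opt}
For each $d\ge3$ there is a constant $C$ with the following property. If $g\ge3$, $n\ge(d-1)^{Cg}$ and $dn$ is even, then some $d$-regular Ramanujan graph on $n$ vertices has girth at least $2g$ and a paired set of size $m(d,g)$.

No $d$-regular graph of girth at least $2g$ has a smaller paired set. Only finitely many such graphs with $\lambda_2\le2\sqrt{d-1}$ have a smaller set of expansion at most $d/2$.
\end{corollary}

Thus the degree range, the eigenvalue bound, the expansion and the set size in Corollary~\ref{cor:opt} are all best possible. We do not determine the best constant in the girth. In particular, we reach $\frac23$ only for bipartite graphs, and in their special degrees the graphs of \cite{KK} have the larger constant $\frac43$. Our graphs are not explicit.

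\subsection{Technical overview}
\paragraph{Overview of the proofs of Theorems~\ref{thm:main} and \ref{thm:sub}.}
Subdivide every edge of a $d$-regular graph $H$ once to get $F$. Then $V(H)$ is paired in every $d$-regular graph containing $F$. The matrix $M_F$ is positive semidefinite but singular. So $F$ lies exactly at the threshold of creating an eigenvalue above $2\sqrt{d-1}$, and no error of the wrong sign can be tolerated.

We attach $F$ to a random regular graph and perform about $n^{1/3}$ switchings, biased so that the extreme eigenvalues move inward. This lowers the effective resolvent at a typical attachment point below its value on the infinite tree, by slightly more than $n^{-1/3}$. We show that the fluctuations of the resolvent are slightly less than $n^{-1/3}$, so there is room for $F$. Further switchings remove the short cycles.

\paragraph{Overview of the proof of Theorem~\ref{thm:bip}.}
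In the graph just described, the cycles of length up to about $\frac23\log_{d-1}n$ lie in clusters of bounded complexity. We show that a bipartite Ramanujan graph has a Ramanujan $2$-lift that unwinds any given family of disjoint cycles. A few such lifts remove all the clusters. The same argument gives bipartite Ramanujan graphs of girth $(1-o(1))\log_{d-1}n$ in every degree (Corollary~\ref{cor:girth}), which we use for $H$.

\subsection{Related work}
\paragraph{Ramanujan graphs of every degree.}
The arithmetic graphs of \cite{LPS,Mor} have logarithmic girth but need $d-1$ to be a prime power. Ramanujan graphs of all degrees are due to Marcus, Spielman and Srivastava \cite{MSS} in the bipartite case and to Huang, McKenzie and Yau \cite{HMY} in general. We use both works.

A recent preprint of OpenAI \cite{OAI} gives a deterministic construction. Its last stage removes a small spectral excess by biased switchings, analyzed through a Schur complement. Our Lemma~\ref{lem:push} is a version of that repair step, proved here in full. What it adds is control of the inverse at the attachment points and the simultaneous removal of $n^{1/3-\eps}$ cycles. The construction in \cite{OAI} has a girth-exclusion parameter of $2\cdot10^{-7}\log_{d-1}n$, but its main theorem makes no claim about girth or vertex expansion.

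\paragraph{Planting subgraphs and removing cycles.}
Attaching a gadget to an expander goes back to \cite{Kah} and was developed in \cite{AGS,MM,AW,DM}. Paredes \cite{Par} removes short cycles while nearly preserving the spectrum. These arguments all allow an error in the eigenvalue bound. The subdivided graph appears in \cite{MM,KK}. Our $M_F$ is a multiple of the Ihara--Bass matrix at $1/\sqrt{d-1}$, and necessary conditions like Theorem~\ref{thm:sub}(2) appear in \cite{Kah,HMMP}. The use of switching invariance to estimate resolvents comes from \cite{BHY,HY}.

\paragraph{Explicit lossless expanders.}
Constant-degree lossless vertex expanders were constructed in \cite{HLMRZ}. Our results show that in no degree can their expansion be certified from the Ramanujan property and an unspecified logarithmic girth alone.

\section{Preliminaries}
Throughout, $d\ge3$ is fixed, $q=d-1$ and $\rho=2\sqrt q$. Positive constants $c,C$ may depend on $d$ and $\eps$. We write $a\lesssim b$ for $|a|\le n^{o(1)}b$, and \emph{whp} for ``with probability $1-o(1)$''. By Markov's inequality, a nonnegative variable with mean $\lesssim b$ is $\lesssim b$ whp. We use this without comment.

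\subsection{Graph theory}
Graphs are simple. The \emph{cycle rank} of a connected graph is $|E|-|V|+1$. Closed nonbacktracking walks are also required to be nonbacktracking at the base point. Such a walk is a cycle if its length is less than twice the girth. Let $Z_L(G)$ be the union of all such walks in $G$ of length at most $L$.

Let $Y$ be a uniformly random $d$-regular graph on $n$ vertices.

\begin{lemma}\label{lem:cycles}
Fix $0<\eps<1$, and let $L\le(1-\eps)\log_qn$ and $r=\lceil2/\eps\rceil$. Whp:
\begin{enumerate}
\item[(a)] $Y$ has $\lesssim q^L$ cycles of length at most $L+1$.
\item[(b)] Each component of $Z_L(Y)$ either is a cycle, or has cycle rank at most $r$ and girth at least $L/r$.
\item[(c)] The cycles of length at most $\frac13\log_qn$ are vertex-disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider connected graphs of minimum degree at least $2$, with $e=O(\log n)$ edges and fixed cycle rank $j$. There are $(\log n)^{O(1)}$ of them. By the configuration model, each has $O(q^en^{1-j})$ copies in $Y$ in expectation. This gives (a). It also shows that whp every connected subgraph with at most $(r+1)L$ edges has cycle rank at most $r$. Likewise, for fixed $\eps'>0$, whp every connected subgraph with at most $(1-\eps')\log_qn$ edges has at most one cycle. The latter gives (c).

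For (b), build a component by adding walks one at a time, each meeting the current union and containing a new edge. Every addition raises the cycle rank. If the rank exceeded $r$, it would do so within $r+1$ walks, which is impossible. If the component has a cycle of length at most $\frac\eps2\log_qn$, no walk can be added to that cycle, so the cycle is the whole component.
\end{proof}

Let $\mu$ be the Kesten--McKay law on $[-\rho,\rho]$, and define $\bar\lambda_i$ by $\mu([\bar\lambda_i,\rho])=i/n$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $A_Y$, with orthonormal eigenvectors $\psi_i$.

\begin{theorem}[Huang--Yau; Huang--McKenzie--Yau]\label{thm:rrg}\leavevmode
\begin{enumerate}
\item[(a)] \cite[Theorem 1.1]{HMY}, \cite[Theorem 1.4]{HY}. With probability $1-n^{-1+o(1)}$, for all $i\ge2$,
\[
\lambda_i-\bar\lambda_i\lesssim n^{-2/3}\min\{i,n+1-i\}^{-1/3},\qquad\|\psi_i\|_\infty^2\lesssim1/n.
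\]
\item[(b)] The local law of \cite[Section 4]{HY}, at vertices with tree neighborhoods. Whp, for $z=\pm\rho+\mathrm in^{-1/2}$ and uniformly over all but $n^{1/10}$ vertices $v$,
\[
((z-A_Y)^{-1})_{vv}=\int\frac{d\mu(x)}{z-x}+o(1).
\]
\item[(c)] \cite[Corollary 1.3]{HMY}. For large $n$, $Y$ is Ramanujan with probability about $0.69$.
\end{enumerate}
\end{theorem}
We fix the $o(1)$ terms in (a), and call a graph \emph{good} if it satisfies those bounds.

A signing $s:E(G)\to\{\pm1\}$ defines a signed adjacency matrix $A_s$ and a $2$-lift of $G$. The spectrum of the lift is the union of the spectra of $A_G$ and $A_s$ \cite{BL}. A cycle is \emph{negative} if its signs have product $-1$. It then lifts to one cycle of twice the length.

\begin{theorem}\label{thm:mss}
Let $G$ have maximum degree at most $d$.
\begin{enumerate}
\item[(a)] \cite{HL}. The matching polynomial $\mathfrak m_G$ is positive on $(\rho,\infty)$.
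\item[(b)] \cite[Theorems 4.4, 5.1 and 5.2]{MSS}. Fix the signs of some edges, and choose the others independently and uniformly. Then $\E\det(xI-A_s)$ is real-rooted, and for some outcome $\lambda_{\max}(A_s)$ is at most its largest root.
\end{enumerate}
\end{theorem}

\subsection{Operator theory}
We write $X_S$ for a principal submatrix, $X_{S,S'}$ for a general block, $\|X\|$ for the operator norm and $\|X\|_{\mathrm F}$ for the Frobenius norm. The following statements come from completing the square and from block inversion.

\begin{fact}\label{fact:la}
Let $X\succ0$ and $R=X^{-1}$.
\begin{enumerate}
\item[(a)] $\ip h{Xh}\ge2\ip uh-\ip u{Ru}$ for all vectors $h,u$.
\item[(b)] In $2\times2$ block form, $(R_{11})^{-1}=X_{11}-X_{12}X_{22}^{-1}X_{21}$ and $R_{12}=-R_{11}X_{12}X_{22}^{-1}$. Also $\|X_{22}^{-1}\|\le\|R\|$, so $\|R_{12}\|\le\|R\|^2\|X_{12}\|$.
\item[(c)] If $V$ is supported on $S\times S$ and $R'=(X-V)^{-1}\succ0$, then $(R'_S)^{-1}=(R_S)^{-1}-V_S$.
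\end{enumerate}
\end{fact}

Fix $\sigma=\pm1$, and let $J$ be the $2\times2$ matrix that swaps coordinates. For $t\ge0$, let $\omega\le q^{-1/2}$ solve $\omega^{-1}+q\omega=\rho+t$, and put
\[
T_t=(\omega^{-1}I-\sigma J)^{-1},\qquad T=T_0=(\sqrt q\,I-\sigma J)^{-1}.
\]
Then $T_t$ is the block of $(\rho+t-\sigma A)^{-1}$ on an edge of the $d$-regular tree. Its diagonal entries are $g_t=\omega/(1-\omega^2)=\int d\mu(x)/(\rho+t-x)$. Its off-diagonal entries are $\sigma\varphi(g_t^2)$, where $\varphi(p)=\sqrt{p+1/4}-1/2$. Direct computation gives
\begin{equation}\label{eq:tree}
(\rho+t)g_t-d\varphi(g_t^2)=1,\qquad T_t=T-q^{1/4}\sqrt t\,T^2+O(t).
\end{equation}

\section{Infinite trees hanging from a finite graph}
The matrix $M_F$ records the effect of completing $F$ to a $d$-regular graph with infinite trees. Taking absolute values of a test vector shows that $M_F\succeq0$ implies $M_F^-\succeq0$.

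\begin{lemma}\label{lem:nec}
If $M_F\not\succeq0$, then only finitely many $d$-regular graphs $G$ with $\lambda_2(G)\le\rho$ admit a locally injective homomorphism $F\to G$.
\end{lemma}
\begin{proof}
At each $v\in V(F)$ hang $d-\deg_F(v)$ infinite $q$-ary trees, each by a single edge. Call the resulting $d$-regular graph $X$. Take $f$ with $\ip f{M_Ff}<0$. Extend it by $f(v)(\theta/\sqrt q)^i$ at distance $i$ from $v$ in these trees, where $0<\theta<1$. Each tree at $v$ contributes
\[
\frac{2f(v)^2}{\sqrt q}\sum_{i\ge1}(\theta^{2i}-\theta^{2i-1})=-\frac{2\theta}{1+\theta}\cdot\frac{f(v)^2}{\sqrt q}
\]
to $\ip f{(\rho-A_X)f}$. So this form tends to $\ip f{M_Ff}$ as $\theta\to1$. After truncating and normalizing, we have a finitely supported unit vector $f$ with $\ip f{A_Xf}>\rho$.

The homomorphism extends to a covering map $X\to G$. Let $\bar f(u)$ be the $\ell^2$ norm of $f$ on the fiber over $u$. Then $\|\bar f\|=1$, and $\ip{\bar f}{A_G\bar f}\ge\ip f{A_Xf}$ by Cauchy--Schwarz. On the other hand, $\ip{\bar f}{A_G\bar f}\le\rho+d\,|\mathrm{supp}\,f|/|V(G)|$. Hence $|V(G)|$ is bounded.
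\end{proof}

\begin{lemma}\label{lem:subdiv}
Let $F$ be obtained from a $d$-regular graph $H$ by subdividing every edge once. Then $M_F\succeq0$, and $V(H)$ is paired in every $d$-regular graph containing $F$. If $\lambda_2(H)\le\rho$, then each $M_F^\sigma$ has only one eigenvalue below some $c=c(d)>0$.
\end{lemma}
\begin{proof}
Let $B$ be the vertex--edge incidence matrix of $H$, so that $BB^T=dI+A_H$. Then
\[
M_F^\sigma=\begin{pmatrix}\rho I&-\sigma B\\-\sigma B^T&(d/\sqrt q)I\end{pmatrix}.
\]
The singular value decomposition of $B$ splits this into scalar blocks $d/\sqrt q$ and $2\times2$ blocks of trace $\rho+d/\sqrt q$ and determinant $d-\lambda_i(H)$. This proves the spectral claims. The vertices of $H$ already have degree $d$ in $F$, so $V(H)$ is paired.
\end{proof}

\section{The resolvent of a random regular graph}
Fix $\sigma=\pm1$ and $n^{-2/3+c}\le t\le n^{-0.6}$. Put
\[
\cL=\rho I-\sigma\Big(A_Y-\frac dn\one\one^T\Big),\qquad R_t=(\cL+t)^{-1},\qquad s_t=(n\sqrt t)^{-1/2}.
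\]
The eigenvalues of $\cL$ are $\rho-\sigma\lambda_i$ for $i\ge2$, together with $\rho$ for the vector $\one$. Note that $n^{-0.7}\le s_t^2\le n^{-2/3}$.

\begin{lemma}\label{lem:good}
If $Y$ is good, then:
\begin{enumerate}
\item[(a)] $\cL\succeq-n^{-2/3+o(1)}I$, and $\cL$ has $O(nt^{3/2})$ eigenvalues that are at most $t$.
\item[(b)] $R_t\succeq cI$, all entries of $R_t$ are $\lesssim1$, and $\frac1n\sum_uR_t(v,u)^2\lesssim s_t^2$ for every $v$.
\item[(c)] $\frac1n\tr R_t-g_t\lesssim1/(nt)\le s_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
The density of $\mu$ vanishes like a square root at $\pm\rho$. So rigidity shows that the $i$th smallest eigenvalue of $\cL$ satisfies $\ell_i\ge c(i/n)^{2/3}-n^{-2/3+o(1)}$. This gives (a), and also $\ell_i+t\ge c((i/n)^{2/3}+t)$. Hence $\sum_i(\ell_i+t)^{-1}=O(n)$ and $\sum_i(\ell_i+t)^{-2}=O(n/\sqrt t)$. Part (b) now follows from $\|\psi_i\|_\infty^2\lesssim1/n$ and $\|\cL\|=O(1)$.

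For (c), replacing each $\lambda_i$ by $\bar\lambda_i$ changes the trace by
\[
\lesssim1+\sum_in^{-2/3}i^{-1/3}\big((i/n)^{2/3}+t\big)^{-2}\lesssim1/t.
\]
Replacing the resulting sum by the integral costs a further $O(1/t)$.
\end{proof}

Two directed edges $(a,b),(a',b')$ are \emph{switchable} if their four ends are distinct and span no other edge. \emph{Switching} them replaces $ab,a'b'$ by $aa',bb'$. If $Y'$ is the resulting graph, then
\[
(Y,(a,b),(a',b'))\mapsto(Y',(a,a'),(b,b'))
\]
is an involution on switchable triples.

\begin{lemma}\label{lem:var}
Whp, the average of $\|(R_t)_{\{a,b\}}-T_t\|^2$ over the directed edges $(a,b)$ of $Y$ is $\lesssim s_t^2$.
\end{lemma}
\begin{proof}
Drop the subscript $t$, and put $z=\rho+t$ and $\zeta_{ab}=R_{aa}R_{bb}-R_{ab}^2-\sigma R_{ab}$. We first show that $\zeta$ is small on average.

Take a switchable triple with $Y$ and $Y'$ both good, and let $S=\{a,b,a',b'\}$. Let $R'$ be the resolvent of $Y'$, and put $X=(R_S)^{-1}$ and $X'=(R'_S)^{-1}$. Both have norm $O(1)$, and $X_{ab}=X'_{ab}-\sigma$ by Fact~\ref{fact:la}(c). Let
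\[
\xi=\|R_{\{a,b\},\{a',b'\}}\|,\qquad\xi'=\|R'_{\{a,a'\},\{b,b'\}}\|.
\]
By Fact~\ref{fact:la}(b), $X'_{ab}\lesssim\xi'$, and $(R_{\{a,b\}})^{-1}$ differs from $X_{\{a,b\}}$ by $\lesssim\xi$. The off-diagonal entry of $(R_{\{a,b\}})^{-1}$ is $-R_{ab}/(R_{aa}R_{bb}-R_{ab}^2)$. It therefore differs from $-\sigma$ by $\lesssim\xi+\xi'$, which gives $\zeta_{ab}\lesssim\xi+\xi'$.

Now choose $Y$ and the two directed edges uniformly. By Lemma~\ref{lem:good}(b) and the involution, $\xi^2$ and $\xi'^2$ each contribute $\lesssim s^2$ in expectation. The event that the edges are not switchable or $Y'$ is not good has probability $\lesssim1/n$, and $\zeta_{ab}\lesssim1$ whenever $Y$ is good. So whp $Y$ is good and $\zeta$ has mean square $\lesssim s^2$ over the edges.

Put $x_a=R_{aa}$. For an edge $ab$, write $p=x_ax_b$ and $y=\sigma R_{ab}$. Then
\[
(y-\varphi(p))(y+1+\varphi(p))=-\zeta_{ab}.
\]
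Since $R\succ0$ we have $|y|\le\sqrt p$, so the second factor is at least $1/2$. Thus
\begin{equation}\label{eq:offdiag}
|\sigma R_{ab}-\varphi(x_ax_b)|\le2|\zeta_{ab}|.
\end{equation}
The diagonal of $(\cL+t)R=I$, together with $R\one=\one/z$, now gives
\begin{equation}\label{eq:sce}
zx_a-\sum_{b\sim a}\varphi(x_ax_b)=1+e_a,\qquad\frac1n\sum_ae_a^2\lesssim s^2.
\end{equation}

Put $u_a=x_a-g$. By the bounds on $\ell_i$ and $\psi_i$, moving the spectral parameter from $\sigma\rho+\mathrm in^{-1/2}$ to $\sigma z$ changes a diagonal entry of the resolvent by $\lesssim n^{-1/4}$. So Theorem~\ref{thm:rrg}(b) gives $u_a=o(1)$ outside a set of $n^{1/10}$ vertices. On that set $u_a\lesssim1$.

Subtract \eqref{eq:tree} from \eqref{eq:sce} and linearize. With $\kappa=g\varphi'(g^2)=\rho/(2d)+o(1)$, we get
\[
\|(z-\kappa d-\kappa A_Y)u\|\le o(1)\|u\|+n^{1/2+o(1)}s.
\]
The matrix on the left is $\frac\rho{2d}(d-A_Y)+o(1)$. It preserves $\one^\perp$, and is bounded below there by a positive constant. The mean of $u$ is $\lesssim s$ by Lemma~\ref{lem:good}(c). Hence $\|u\|^2\lesssim ns^2$. This handles the diagonal entries. The off-diagonal entries follow from \eqref{eq:offdiag}, since $\varphi$ is Lipschitz.
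\end{proof}

Edges on short cycles are not uniformly distributed, so they need a separate estimate. Let $L=(\frac13-\eps)\log_qn$. On each cycle $C$ of length at most $L$, \emph{mark} one directed edge. Give it an independent uniform directed edge as \emph{partner}. Let $S_C$ be the set of their ends, and let $V_C$ be the change in the adjacency matrix when they are switched.

\begin{lemma}\label{lem:cyc}
Whp, $((R_t)_{S_C})^{-1}-\sigma V_C\succeq n^{-o(1)}I$ for every $C$, and
\[
\sum_{C\ne C'}\|(R_t)_{S_C,S_{C'}}\|_{\mathrm F}^2\lesssim n^{-2\eps}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cycles} and a union bound, whp the cycles are disjoint, and each partner is at distance at least $2$ from all the cycles and from the other partners. We restrict to this event and to good $Y$.

Switching at a cycle of length $\ell$ turns it into a path $a',a,\dots,b,b'$ of length $\ell+1$ in $Y'$. The graph $Y'$ and this path determine $Y$, the cycle, the marked edge and the partner. A $d$-regular graph has $dnq^\ell$ nonbacktracking walks of length $\ell+1$, and each partner has probability $1/(dn)$. So the expected number of $C$ for which $Y'$ is not good is $\lesssim q^L/n=o(1)$. If $Y'$ is good, the first claim follows from Fact~\ref{fact:la}(c) and Lemma~\ref{lem:good}(b).

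For the second claim, switch at both $C$ and $C'$, obtaining $Y''$ with resolvent $R''$. Suppose $Y''$ is good. By Fact~\ref{fact:la}(c), the inverses of $(R_t)_{S_C\cup S_{C'}}$ and $R''_{S_C\cup S_{C'}}$ have the same off-diagonal block. Two uses of Fact~\ref{fact:la}(b) give
\[
\|(R_t)_{S_C,S_{C'}}\|\lesssim\|R''_{S_C,S_{C'}}\|.
\]
If $Y''$ is not good, the left side is still $\lesssim1$.

As before, $Y''$ and the two resulting paths determine the original data. So we may bound the expectation by a sum over all pairs of nonbacktracking walks in $Y''$. Each position of a uniform nonbacktracking walk is a uniform vertex. By Lemma~\ref{lem:good}(b), the expectation is $\lesssim q^{2L}(s_t^2+1/n)\lesssim n^{-2\eps}$.
\end{proof}

\section{Planting a graph in a high-girth Ramanujan graph}
\begin{proposition}\label{prop:plant}
Fix $0<\eps\le1/10$. Let $n$ be large with $dn$ even, and put $N=n^{\eps/100}$ and $L=(\frac13-\eps)\log_qn$. Let $F$ have maximum degree at most $d$ and at most $n^{1/3}$ vertices, with $d|V(F)|$ even. Suppose that $M_F\succeq0$, and that each $M_F^\sigma$ has at most $N$ eigenvalues below $1/\log n$.

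Then $F$ is an induced subgraph of a $d$-regular Ramanujan graph $G$ on $n+|V(F)|$ vertices with the following property. The cycles of length at most $2L$ that are not contained in $F$ all have length greater than $L$, and the components of their union have cycle rank $O(1)$.
\end{proposition}

The proof takes up this section. We use the scales
\[
\delta=N^2n^{-2/3},\qquad t_1=N^{56}n^{-2/3},\qquad\Delta=N^{62}n^{-2/3},\qquad K=\lceil N^7n^{1/3}\rceil.
\]
Since $N\le n^{0.001}$, the previous section applies to $t=\delta,3\delta,t_1,\Delta$.

\subsection{The construction}
Take a random $Y$, which is good whp. Make three kinds of changes, sampled independently given $Y$.
\begin{enumerate}
\item \emph{Cycle switchings.} Switch each marked edge with its partner, as in Lemma~\ref{lem:cyc}.
\item \emph{Biased switchings.} For $\tau=\pm1$ let $I^\tau=\{i\ge2:\rho-\tau\lambda_i\le4\delta\}$, so that $|I^\tau|=O(N^3)$. Draw $K$ independent pairs of directed edges $(a,b),(a',b')$, with density
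\begin{equation}\label{eq:tilt}
1-\frac n{N^4}\sum_{\tau=\pm1}\tau\sum_{i\in I^\tau}\psi_i(a)\psi_i(a')
\end{equation}
relative to the uniform law, and switch each pair. This density is $1+o(1)$. Each of the two edges is uniform, because $\psi_i\perp\one$.
\item \emph{Attachments.} Give each $v\in V(F)$ exactly $d-\deg_F(v)$ half-edges, and group all the half-edges into pairs in a fixed way. For each pair draw a uniform directed edge of $Y$, delete it, and join its ends to the two corresponding vertices of $F$.
\end{enumerate}
Call the result $G$. Let $P$ list the ends of the switched edges, and let $Q$ list the ends of the attachment edges. For $p\in Q$, let $v(p)$ be its new neighbor in $F$. Whp $|P|=O(K)$ and $|Q|\le dn^{1/3}$. When computing expectations we treat $P$ and $Q$ as index sets, so repeated vertices cause no difficulty.

\subsection{The girth}
Call the deleted edges other than the marked ones \emph{sampled}, and call their ends sampled too. Given all the other edges, a sampled edge has density at most $2$ relative to the uniform law. By Lemma~\ref{lem:cycles} and a union bound, the following hold whp.
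\begin{enumerate}
\item[(i)] Every sampled edge is at distance greater than $L$ in $Y$ from every other deleted edge. The failure probability is $O(K^2q^L/n)$.
\item[(ii)] No sampled edge lies on a cycle of $Y$ of length at most $2L+1$. The failure probability is $\lesssim Kq^{2L}/n$.
\end{enumerate}
The marked edges are also pairwise disjoint. So $G$ is simple and $d$-regular, $F$ is induced, and each vertex of $Y$ meets at most one new edge.

Suppose that a cycle of $G$ of length at most $2L$ uses a new edge. Call its maximal subpaths of old edges of $Y$ \emph{links}. Every new edge has a sampled end. By (i) and (ii), a link with a sampled end joins two different deleted edges and has length greater than $L$. So there is exactly one such link, and two cases remain.

In the first case the cycle has one new edge, and the link joins the two deleted edges of one switching. The probability that this occurs is $O(Kq^{2L}/n)$.

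In the second case the cycle has two new edges, each with one sampled end, and the link joins those ends. Their other ends are joined by a path of some length $i$. This path lies either in $F$, or in $Y$ between two marked edges. For each $i$ there are $O(Kq^i)$ candidate pairs of new edges, determined by $F$ and $Y$ before any sampling. Each pair has its sampled edges within distance $2L-i$ with probability $O(q^{2L-i}/n)$. The total probability is $O(LKq^{2L}/n)=o(1)$.

So whp every cycle of length at most $2L$ lies in $F$ or in $Y$. The cycles of $Y$ of length at most $L$ have been destroyed. Lemma~\ref{lem:cycles}(b) now gives the last sentence of the proposition.

\subsection{The spectrum}
Put $A_G^\circ=A_G-\frac dn\one_Y\one_Y^T$, where $\one_Y$ is the indicator of $V(Y)$. It suffices to prove that $\rho-\sigma A_G^\circ\succeq0$ whp for each $\sigma$. Indeed, $A_G$ exceeds $A_G^\circ$ by a positive semidefinite matrix of rank one, so this gives $\lambda(G)\le\rho$.

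Fix $\sigma$. For a switching on the four vertices $S$, let $V_S$ be the change in the adjacency matrix. On $\R^Q$, let $T$ act block-diagonally, with one block for each attachment edge. Expanding both sides shows that
\begin{equation}\label{eq:split}
\ip f{(\rho-\sigma A_G^\circ)f}=\cE(f_Y)-\ip{f_Q}{T^{-1}f_Q}+\Lambda(f),
\end{equation}
where
\begin{align*}
\cE(f_Y)&=\ip{f_Y}{\cL f_Y}-\sigma\sum_S\ip{f_S}{V_Sf_S},\\
\Lambda(f)&=\sqrt q\sum_{p\in Q}\Big(f(p)-\frac{\sigma f(v(p))}{\sqrt q}\Big)^2+\ip{f_F}{M_F^\sigma f_F}.
\end{align*}

Let $W$ be spanned by the eigenvectors of $\cL$ with eigenvalue at most $\Delta$. Then $W\perp\one$ and $\dim W=O(N^{93})$. Let $B$ equal $\cL^{-1}$ on $W^\perp$ and $0$ on $W$. Define
\[
\Phi=2R_\delta-R_{3\delta},\qquad\Theta=N^6B_{Q,P}B_{P,Q}.
\]
The matrix $\Phi$ is chosen to dominate $\cL^{-1}$ away from the spectral edge while having a smaller diagonal than the tree.

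\begin{lemma}\label{lem:push}
Whp, for all $f\in\R^{V(Y)}$ and $y\in\R^Q$,
\[
\cE(f)\ge2\ip y{f_Q}-\ip y{(\Phi_Q+\Theta)y}.
\]
\end{lemma}
\begin{proof}
Write $f=w+h$ with $w\in W$ and $h\in W^\perp$.

\emph{Decoupling the switchings.} Let $D$ be the block-diagonal matrix on $P$ with block $T\oplus T$ for each biased switching and block $(R_{t_1})_{S_C}$ for each cycle switching. We compare $(R_{t_1})_P$ with $D$ in three parts.
\begin{itemize}
\item Entries between an edge of a biased switching and any other edge have mean square $\lesssim s_{t_1}^2$, by Lemma~\ref{lem:good}(b).
\item The $2\times2$ blocks on edges of biased switchings are covered by Lemma~\ref{lem:var}, and $\|T_{t_1}-T\|=O(\sqrt{t_1})$.
\item Entries between different cycle switchings are covered by Lemma~\ref{lem:cyc}.
\end{itemize}
Using Frobenius norms for the fluctuations, we get whp
\[
\|(R_{t_1})_P-D\|\lesssim Ks_{t_1}+\sqrt{t_1}+n^{-\eps}\lesssim N^{-7}.
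\]
Since $t_1/\Delta=N^{-6}$, we have $B\preceq(1+N^{-6})R_{t_1}$. Hence $B_P+N^{-6}I\preceq D+\theta I$ for some $0<\theta\lesssim N^{-6}$.

Apply Fact~\ref{fact:la}(a) on $W^\perp$, with the vector $u$ equal to $y$ on $Q$, to $y'=(D+\theta)^{-1}h_P$ on $P$, and to $0$ elsewhere. Since $2\ip y{B_{Q,P}y'}\le\ip y{\Theta y}+N^{-6}\|y'\|^2$, we obtain
\begin{equation}\label{eq:h}
\ip h{\cL h}\ge2\ip y{h_Q}-\ip y{(B_Q+\Theta)y}+\ip{h_P}{(D+\theta)^{-1}h_P}.
\end{equation}

\emph{One switching.} Let $X=(D_S)^{-1}$. It has norm $O(1)$, so $(D_S+\theta)^{-1}\succeq X-C\theta$. Minimizing over $h_S$ gives
\begin{multline*}
\ip{h_S}{(D_S+\theta)^{-1}h_S}-\sigma\ip{f_S}{V_Sf_S}\\
\ge-\sigma\ip{w_S}{V_Sw_S}-\ip{V_Sw_S}{(X-\sigma V_S-C\theta)^{-1}V_Sw_S},
\end{multline*}
provided that $X-\sigma V_S-C\theta\succ0$.

For a cycle switching, Lemma~\ref{lem:cyc} verifies this condition and bounds the right side below by $-n^{o(1)}\|w_S\|^2$. There are $\lesssim n^{1/3-\eps}$ cycle switchings, and $\|w\|_\infty^2\lesssim N^{93}\|w\|^2/n$. So together they contribute at least $-o(\delta)\|w\|^2$.

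For a biased switching, let $J_0$ and $J_1$ be the adjacency matrices of the old and new matchings on $S$. Then $X=\sqrt q-\sigma J_0$ and $X-\sigma V_S=\sqrt q-\sigma J_1$, and both are at least $\sqrt q-1$. Put $\chi=Xw_S$, so that $\chi_a=\sqrt q\,w(a)-\sigma w(b)$, and similarly at the other three vertices. The right side equals $\beta_S(w)+O(\theta)\|w_S\|^2$, where
\[
\beta_S(w)=\ip\chi{\big(X^{-1}-(X-\sigma V_S)^{-1}\big)\chi}
=\frac{2\sigma}{q-1}\big(\chi_a\chi_b+\chi_{a'}\chi_{b'}-\chi_a\chi_{a'}-\chi_b\chi_{b'}\big).
\]

\emph{The effect of the bias.} Write $w=\sum c_i\psi_i$. For a uniform directed edge,
\[
\E\,\psi_i(a)\psi_j(a)=\frac{1_{i=j}}n,\qquad\E\,\psi_i(a)\psi_j(b)=\frac{1_{i=j}\lambda_i}{dn}.
\]
Therefore
\[
\sigma\E\chi_a\chi_b=\sigma\E\chi_{a'}\chi_{b'}=-\frac{\ip w{\cL w}}n\ge-\frac\Delta n\|w\|^2.
\]
We have $\E\chi_a=\E\chi_b=0$, and $c_i=0$ for $i\in I^{-\sigma}$. So \eqref{eq:tilt} gives
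\[
-\sigma\E\chi_a\chi_{a'}=\frac1{nN^4}\sum_{i\in I^\sigma}c_i^2\Big(\sqrt q-\frac{\sigma\lambda_i}d\Big)^2,\qquad
-\sigma\E\chi_b\chi_{b'}=\frac1{nN^4}\sum_{i\in I^\sigma}c_i^2\Big(\frac{\sqrt q\,\lambda_i}d-\sigma\Big)^2.
\]
Let $\Pi_0$ project onto the span of $\{\psi_i:i\in I^\sigma\}$. Since $\sqrt q-\sigma\lambda_i/d\ge\sqrt q-1$, summing over the $K$ switchings gives
\[
\E\sum_S\beta_S(w)\ge cN\delta\|\Pi_0w\|^2-o(\delta)\|w\|^2.
\]
Also $\theta\,\E\sum_S\|w_S\|^2=4\theta K\|w\|^2/n=o(\delta)\|w\|^2$.

In the eigenbasis of $W$, the forms $\beta_S(w)$ and $\|w_S\|^2$ have entries $\lesssim1/n$, and different switchings are independent. So whp each of the two sums differs from its mean by $\lesssim\sqrt KN^{93}/n=o(\delta)$ in Frobenius norm. Combining this with \eqref{eq:h}, whp for all $f$ and $y$,
\begin{equation}\label{eq:w}
\cE(f)\ge\ip w{(\cL+cN\delta\Pi_0-o(\delta))w}+2\ip y{h_Q}-\ip y{(B_Q+\Theta)y}.
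\end{equation}

\emph{Comparison with $\Phi$.} An eigenvalue $\ell\ge-o(\delta)$ of $\cL$ corresponds to the eigenvalue
\[
\frac{(\ell+\delta)(\ell+3\delta)}{\ell+5\delta}=\ell-\delta+\frac{8\delta^2}{\ell+5\delta}
\]
of $\Phi^{-1}$. This lies in $(0,4\delta]$ if $\ell\le4\delta$, and is at most $\ell-\delta/9$ otherwise. Let $\Pi_W$ project onto $W$. The first term of \eqref{eq:w} is then at least
\[
\ip w{\Phi^{-1}w}\ge2\ip y{w_Q}-\ip y{(\Phi\Pi_W)_Qy}.
\]
Moreover $\Phi\Pi_W+B\preceq\Phi$. The lemma follows.
\end{proof}

Take $y=T^{-1}f_Q$ in Lemma~\ref{lem:push}. By \eqref{eq:split}, the next lemma completes the proof of Proposition~\ref{prop:plant}.

\begin{lemma}\label{lem:attach}
Whp, for every $f\in\R^{V(G)}$ and $y=T^{-1}f_Q$,
\[
\ip y{(T-\Phi_Q-\Theta)y}+\Lambda(f)\ge0.
\]
\end{lemma}
\begin{proof}
Let $\Pi$ project $\R^Q$ onto the span of the vectors $\xi\circ v$, where $\xi$ ranges over the eigenvectors of $M_F^\sigma$ with eigenvalue below $1/\log n$. Then $\Pi$ has rank at most $N$. Let $f_1$ be the component of $f_F$ orthogonal to these eigenvectors. We have $\|f_1\circ v\|^2\le d\log n\,\ip{f_F}{M_F^\sigma f_F}$, and
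\[
(I-\Pi)f_Q=(I-\Pi)\big(f_Q-\sigma q^{-1/2}f_F\circ v\big)+\sigma q^{-1/2}(I-\Pi)(f_1\circ v).
\]
Hence $\Lambda(f)\ge c\|(I-\Pi)f_Q\|^2/\log n$. Define
\[
\Omega=\sqrt\delta\,I+\frac{I-\Pi}{\log n},\qquad X=\Omega^{-1/2}T^{-1}.
\]
These matrices do not depend on the sampled edges, and
\[
\|X\|_{\mathrm F}^2\le C\tr\Omega^{-1}\le C\big(N/\sqrt\delta+|Q|\log n\big)\lesssim n^{1/3}.
\]

From now on, expectations are over the attachment edges only. By Lemma~\ref{lem:var} and \eqref{eq:tree}, each diagonal $2\times2$ block of $\E\Phi_Q$ equals
\[
2T_\delta-T_{3\delta}+O(n^{o(1)}s_\delta)=T-(2-\sqrt3)q^{1/4}\sqrt\delta\,T^2+o(\sqrt\delta).
\]
Here we used $s_\delta=N^{-3/2}\sqrt\delta$. The other entries are $O(1/n)$, since $\Phi$ has constant row sums of size $O(1)$. As $|Q|/n=o(\sqrt\delta)$, we get $\E\Phi_Q\preceq T-c\sqrt\delta\,I$. Therefore
\begin{equation}\label{eq:slack}
\ip y{(T-\E\Phi_Q)y}+\Lambda(f)\ge c\ip{f_Q}{\Omega f_Q}.
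\end{equation}

Put $E=\Phi_Q-\E\Phi_Q$. Its $2\times2$ blocks have mean square $\lesssim s_\delta^2$, by Lemmas~\ref{lem:good}(b) and \ref{lem:var}. An off-diagonal block has mean zero given either one of its two edges, again because the row sums are constant. So blocks indexed by different unordered pairs of attachment edges, including the diagonal blocks, are uncorrelated. It follows that
\[
\E\|XEX^T\|_{\mathrm F}^2\lesssim s_\delta^2\|X\|_{\mathrm F}^4\lesssim N^{-1}.
\]

For fixed $p\in P$, the vector $B_{Q,p}$ has independent blocks, and its entries have mean $1/(\rho n)$. They have variance $\lesssim s_\Delta^2$, because $B^2\preceq4R_\Delta^2$. Hence
\[
\E\tr(X\Theta X^T)\lesssim N^6K\|X\|_{\mathrm F}^2\big(s_\Delta^2+|Q|/n^2\big)\lesssim N^{-18}.
\]
Thus $\|X(E+\Theta)X^T\|=o(1)$ whp. Since $y=X^T\Omega^{1/2}f_Q$, this gives $\ip y{(E+\Theta)y}\le o(1)\ip{f_Q}{\Omega f_Q}$. Subtracting this from \eqref{eq:slack} proves the lemma.
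\end{proof}

\section{Raising the girth by lifts}
\begin{lemma}\label{lem:neg}
Let $G$ be a $d$-regular bipartite Ramanujan graph, and let $\mathcal C$ be a family of vertex-disjoint cycles in $G$. Some signing makes every cycle of $\mathcal C$ negative and defines a bipartite Ramanujan $2$-lift.
\end{lemma}
\begin{proof}
Fix signs on the cycles of $\mathcal C$ that make them negative, and choose the other signs at random. Expand $\det(xI-A_s)$ over disjoint unions of edges and cycles. A cycle contributes $-2$ times the product of its signs. Every cycle not in $\mathcal C$ contains a random edge, so the terms containing it have mean zero. Hence
\[
\E\det(xI-A_s)=\sum_{\mathcal S\subseteq\mathcal C}2^{|\mathcal S|}\,\mathfrak m_{G-V(\mathcal S)}(x).
\]
This is positive for $x>\rho$ by Theorem~\ref{thm:mss}(a). By Theorem~\ref{thm:mss}(b), some outcome has $\lambda_{\max}(A_s)\le\rho$. Lifts of bipartite graphs are bipartite, so the lift is bipartite Ramanujan.
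\end{proof}

\begin{lemma}\label{lem:lift}
Let $G$ be a $d$-regular Ramanujan graph. Suppose that each component of $Z_L(G)$ either is a cycle, or has cycle rank at most $r$ and girth at least $L/r$. Then $G$ has a bipartite Ramanujan lift of degree $O_r(L)$ and girth greater than $L$.
\end{lemma}
\begin{proof}
Pass to the bipartite double cover, which is bipartite Ramanujan. All further lifts come from Lemma~\ref{lem:neg}. In any lift, a cycle of length at most $L$ projects into $Z_L(G)$. So it suffices to raise the girth of the preimage of $Z_L(G)$ above $L$.

Let $Z$ be the union of the components that are not cycles. We treat it in rounds. Suppose that a round starts with a lift of degree $k$, and let $\widetilde Z$ be the preimage of $Z$. Each component of $\widetilde Z$ has cycle rank at most $kr$, and hence at most $2^{kr}$ cycles. Number the cycles within each component.

For $j=1,\dots,2^{kr}$ in turn, take a lift that makes negative every cycle lying over a $j$th cycle. These cycles are vertex-disjoint, so Lemma~\ref{lem:neg} applies. At the end of the round, no cycle of $\widetilde Z$ has a lift of the same length. A closed nonbacktracking walk in $\widetilde Z$ shorter than twice its girth is a cycle. So the girth of the preimage of $Z$ has at least doubled. After $\lceil\log_2r\rceil+1$ rounds it exceeds $L$, and the degree is $O_r(1)$.

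The preimage of the remaining components is a union of disjoint cycles. Making all of them negative doubles their lengths, so $\lceil\log_2L\rceil$ more lifts finish the proof.
\end{proof}

\begin{corollary}\label{cor:girth}
For $d\ge3$, $\eps>0$ and all large $m$, there is a $d$-regular bipartite Ramanujan graph with at least $m$ and at most $O(m\log m)$ vertices, and with girth greater than $(1-\eps)\log_qm$.
\end{corollary}
\begin{proof}
We may take $m$ even. By Theorem~\ref{thm:rrg}(c), some Ramanujan graph on $m$ vertices satisfies Lemma~\ref{lem:cycles}(b) with $L=(1-\eps)\log_qm$. Apply Lemma~\ref{lem:lift}.
\end{proof}

\section{High-girth Ramanujan graphs with lossy vertex expansion}
We may assume that $\eps$ is small. When we apply Proposition~\ref{prop:plant}, we add an isolated vertex to $F$ if needed to make $d|V(F)|$ even. This adds only the eigenvalue $(q-1)/\sqrt q$ to $M_F^\sigma$. To obtain exactly $n$ vertices, we apply the proposition with $n-|V(F)|$ in place of $n$.

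\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $H$ from Corollary~\ref{cor:girth} with $m=\lfloor n^{1/6}/\log^2n\rfloor$, and let $F$ be its subdivision. Then $|V(H)|\le n^{1/6}$, and $F$ has girth greater than $(\frac13-\eps)\log_qn$. By Lemma~\ref{lem:subdiv}, Proposition~\ref{prop:plant} applies, and we use it with $\eps/2$. The set $V(H)$ is paired in the resulting graph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
Take $H$ from Corollary~\ref{cor:girth} with $m=\lfloor n^{1/3-\eps/2}\rfloor$. Its subdivision $F$ has at most $n^{1/3}$ vertices and girth greater than $2L=(\frac23-2\eps)\log_qn$. Proposition~\ref{prop:plant} gives a Ramanujan graph $G\supseteq F$ of girth greater than $L$. So the closed nonbacktracking walks of length at most $2L$ in $G$ are cycles, and none of them lies in $F$. The components of $Z_{2L}(G)$ therefore have cycle rank $O(1)$.

Lemma~\ref{lem:lift} gives a bipartite Ramanujan lift of degree $O(\log n)$ and girth greater than $2L$. The preimage of $V(H)$ is paired and has size $\lesssim n^{1/3-\eps/2}$. Replacing $\eps$ by $\eps/3$ gives the theorem.
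\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
For part 1, apply Proposition~\ref{prop:plant} with $\eps=1/10$. The hypothesis on small eigenvalues holds because $|V(F)|\le N$, and we have $\frac13-\frac1{10}>\frac15$. Part 2 follows from Lemma~\ref{lem:nec}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:opt}]
Erd\H os and Sachs \cite{ES} proved that $m(d,g)=O(q^g)$. For the existence claim, subdivide a graph attaining $m(d,g)$, and apply Lemma~\ref{lem:subdiv} and Theorem~\ref{thm:sub}(1).

Next let $U$ be paired in a $d$-regular graph $G$ of girth at least $2g$. Form a $d$-regular multigraph on $U$, with one edge for each vertex of $\Gamma(U)$. A cycle of length $j\ge2$ in it gives a closed nonbacktracking walk of length $2j$ in $G$. So the multigraph is simple and has girth at least $g$. Hence $|U|\ge m(d,g)$.

Finally, suppose that $0<|U|<m(d,g)$ and $|\Gamma(U)|\le d|U|/2$. Let $F$ be the bipartite graph between a copy of $U$ and a copy of $\Gamma(U)$, with adjacency as in $G$. It maps locally injectively to $G$, and there are finitely many possibilities for it. By Lemma~\ref{lem:nec}, it suffices to show that $M_F\not\succeq0$.

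Let $k_v$ be the degree in $F$ of $v\in\Gamma(U)$, and put $\alpha(k)=k/(q-1+k)$. Let $f$ equal $1$ on $U$ and $\sqrt q\,\alpha(k_v)$ at $v$. Using $d|U|=\sum_vk_v$, we get
\[
\ip f{M_Ff}=\rho|U|-\sqrt q\sum_vk_v\alpha(k_v)=\frac{\sqrt q\,(q-1)}d\sum_v(2-k_v)\alpha(k_v).
\]
The function $\alpha$ is strictly increasing. The set $U$ is too small to be paired, so some $k_v\ne2$. Hence the last sum is strictly less than
\[
\alpha(2)\sum_v(2-k_v)=\alpha(2)\big(2|\Gamma(U)|-d|U|\big)\le0.\qedhere
\]
\end{proof}

\end{document}
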